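\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{te}{Theorem}[section]
\newtheorem{prop}[te]{Proposition}
\newtheorem{lem}[te]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\def\x{{\boldsymbol x}}\def\y{{\boldsymbol y}}\def\a{{\boldsymbol a}}\def\u{{\boldsymbol u}}
\def\R{{\mathbb R}}\def\Q{{\mathbb Q}}\def\Z{{\mathbb Z}}\def\F{{\mathbb F}}
\def\P{{\mathbb P}}\def\A{{\mathbb A}}
\def\fA{{\mathfrak A}}\def\fE{{\mathfrak E}}\def\fM{{\mathfrak M}}\def\fN{{\mathfrak N}}
\def\fJ{{\mathfrak J}}\def\fs{{\mathfrak s}}
\def\cP{{\mathcal P}}\def\cG{{\mathcal G}}\def\cK{{\mathcal K}}\def\cZ{{\mathcal Z}}\def\cD{{\mathcal D}}

\begin{document}
\title[The failure of the Hasse principle]{The failure of the Hasse principle for homogeneous polynomials with random coefficients}
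\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $d$ be sufficiently large, let $n>d$, and put $N=\binom{n+d-1}{d}$. We count the integer forms of degree $d$ in $n$ variables, with coefficients at most $A$ in absolute value, which are everywhere locally soluble but have no nontrivial rational zero. For even $d$ we show that their number is asymptotic to $c_{d,n}A^{N-2n}$ with an explicit constant $c_{d,n}>0$. For odd $d$ it is $O(A^{N-cn^2})$ with an absolute constant $c>0$. In both cases only $O(A^{N-nd^{1/20}})$ of these forms are non-singular. Consequently the Hasse principle holds for almost all forms in every set of coefficient vectors that grows faster than $A^{N-2n}$, and for even $d$ this threshold is sharp.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article concerns the frequency with which a hypersurface of degree $d$ in $\P^{n-1}_\Q$ fails the Hasse principle. A conjecture of Colliot-Th\'el\`ene predicts that a non-singular hypersurface never does so when $n>d$ and $n\geq5$ (see \cite{PV}). Birch \cite{Bi} proved this for $n>(d-1)2^d$, and the recent refinements of his work, such as \cite{DW}, still require exponentially many variables.

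More is known on average. For $\a\in\Z^N$ with $N=\binom{n+d-1}{d}$, let $f_\a$ be the form of degree $d$ in $n$ variables with coefficient vector $\a$, and let $V_\a\subseteq\P^{n-1}$ be its zero locus. Put $\fA(A)=\Z^N\cap[-A,A]^N$ and
\[
\fE(A)=\{\a\in\fA(A):\ V_\a(\Q_v)\neq\emptyset\text{ for all places }v,\ \ V_\a(\Q)=\emptyset\}.
\]
Poonen and Voloch \cite{PV} showed that a positive proportion of the $V_\a$ are everywhere locally soluble, plane conics excepted, and conjectured that $\#\fE(A)=o(A^N)$ when $n>d$. Browning, Le Boudec and Sawin \cite{BLS} proved this, except for cubic surfaces, in the form
\begin{equation}\label{bls}
\#\fE(A)\ll A^N(\log A)^{-1/(48(n-1))}.
\end{equation}
The case of cubic surfaces was settled by Browning and Zanoli \cite{BZ}, again with a logarithmic saving.

A bound such as \eqref{bls} says nothing about thin sets of coefficients. Let $\fA(A;P)$ be the set of $\a\in\fA(A)$ with $P(\a)=0$, where $P$ is a non-singular form of degree $k\geq 2$. Lee, Lee and Yeon \cite{LLY} found the limiting proportion $c_P$ of everywhere locally soluble $V_\a$ in $\fA(A;P)$ when $(k-1)2^k<N$. Yeon \cite{Ye} proved that almost all members of $\fA(A;P)$ satisfy the Hasse principle when $d\geq14$, $k\leq d$ and $n\geq32d+17$, and asked what happens over more general sets.

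In this paper we determine the exceptional set itself. Some notation is needed for the leading constant. Suppose that $d$ is even, and let $\eta\in\P^{n-1}(\overline\Q)$ be a point of degree $2$, with conjugate $\bar\eta$. Let $W_\eta\subset\R^N$ be the space of forms singular at $\eta$ and $\bar\eta$, which has codimension $2n$. Put $\Lambda_\eta=W_\eta\cap\Z^N$, and let $\cK_\eta$ be the cone of non-negative forms in $W_\eta$. Let $\mu_{\eta,p}$ be the Haar probability that a form in $\Lambda_\eta\otimes\Z_p$ has a nontrivial $p$-adic zero. Our first theorem is an asymptotic formula for the number of counterexamples to the Hasse principle.

\begin{te}\label{thm1}
There is an absolute constant $d_0$ with the following property. If $d\geq d_0$ is even and $n>d$, then
\[
\#\fE(A)\sim c_{d,n}A^{N-2n}\qquad(A\to\infty),
\]
where
\[
c_{d,n}=2\sum_{\{\eta,\bar\eta\}}\frac{\operatorname{vol}(\cK_\eta\cap[-1,1]^N)}{\det\Lambda_\eta}\prod_p\mu_{\eta,p}.
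\]
The sum runs over all conjugate pairs of real points of degree $2$. It converges, and $c_{d,n}>0$.
\end{te}

\begin{rmk}
The main term counts semidefinite forms whose only real zeros are two conjugate singular points. Such forms plainly have no rational zero. The substance of the theorem is that all other counterexamples together are negligible in comparison.
\end{rmk}

Asymptotic counts of counterexamples have been obtained in special families, such as the Ch\^atelet surfaces studied by de la Bret\`eche and Browning \cite{BB}, where the Brauer--Manin obstruction is known to be the only one. No such input is available here. Our second theorem shows that non-singular counterexamples, which should not exist at all, are far rarer than those of Theorem \ref{thm1}.

\begin{te}\label{thm2}
There are absolute constants $d_0$ and $c>0$ such that, for $d\geq d_0$ and $n>d$,
\[
\#\{\a\in\fE(A):\ V_\a\text{ is non-singular}\}\ll A^{N-nd^{1/20}}.
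\]
If $d$ is odd, then $\#\fE(A)\ll A^{N-cn^2}$.
\end{te}

\begin{rmk}
Let $\mathcal S\subseteq\Z^N$ be any set with $A^{2n-N}\#(\mathcal S\cap\fA(A))\to\infty$. By the two theorems, almost all $\a\in\mathcal S$ satisfy the Hasse principle. No equidistribution or algebraic structure is required of $\mathcal S$. For even $d$ the exponent $N-2n$ cannot be lowered, but for the non-singular members of $\mathcal S$ it may be replaced by $N-nd^{1/20}$.

The thin sets of \cite[Theorem 1.1]{LLY} have $\asymp A^{N-k}$ elements, with $k<\log_2N<2n$. Hence, for $d\geq d_0$ and all $n>d$, the constant $c_P$ of that theorem is also the proportion of $\a\in\fA(A;P)$ for which $V_\a$ has a rational point.
\end{rmk}

The constant $d_0$ is effective but very large, and we have not computed it. We prove nothing for small degrees.

The proof has two parts. First we show that, with very few exceptions, a locally soluble form has a rational zero unless it is extremely close to being semidefinite. As in \cite{BLS} we estimate a second moment, and as in \cite{Za,BZ} we first discard badly behaved points. Here, however, the points have height $A^{n^4}$, and the lattice point counts of those papers are replaced by Fourier analysis.

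A nearly semidefinite form with a real zero is nearly singular at that zero. In the second part we show that nearly singular forms are, with very few exceptions, exactly singular at an algebraic point of small degree and height. For this we study the set of scales occupied by the values of small integer polynomials at a real point.

\section*{Notation}
Throughout, $d\geq d_0$, $n>d$, and $A$ is large in terms of $n$. Implicit constants may depend on $n$, $d$ and $\epsilon$. We identify $\a$ with the form $F=f_\a$. We write $|\x|$ for the supremum norm, $\|\theta\|$ for the distance from $\theta$ to $\Z$, and $e(\theta)=e^{2\pi i\theta}$. Monomials are written $\x^I$. The height of a polynomial is the largest absolute value of its coefficients. For a vector $\eta$ of algebraic numbers, $\deg\eta=[\Q(\eta):\Q]$, and $H(\eta)$ is the absolute multiplicative Weil height of $(\eta:1)$.

\section{Preliminaries}

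We shall use the geometric sieve of Ekedahl \cite{Ek} in the form given by Bhargava \cite[Theorem 3.3]{Bh}. If $Y\subset\A^M_\Z$ is closed and $Y_\Q$ has codimension $\rho\geq2$, then for $X$ large in terms of $Y$,
\begin{equation}\label{sieve}
\#\{\a\in\Z^M:|\a|\leq A,\ \a\bmod p\in Y(\F_p)\text{ for some }p>X\}\ll_Y\frac{A^M}{X^{\rho-1}}+A^{M-\rho+1}.
\end{equation}

\subsection{Local densities}
Let $\sigma_F(q)$ be $q$ times the proportion of those $\x\bmod q$ with $(\x,q)=1$ that satisfy $F(\x)\equiv0\pmod q$. We call $F$ \emph{degenerate modulo $q$} if, at some $\xi\in\Z^n$ with $(\xi,q)=1$, all principal $5\times5$ minors of the Hessian matrix of $F$ vanish modulo $q$. Let $q_F\leq\infty$ be the supremum of such $q$. When $q_F$ is finite, these $q$ are exactly its divisors. Let $\cZ\subset\A^N_\Z$ be the projection of the closed subscheme of $\P^{n-1}\times\A^N$ defined by these minors.

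\begin{lem}\label{degen}
There is an absolute constant $c>0$ such that $\cZ_\Q$ has codimension at least $cn^2$, and $q_F\leq A^{1/2}$ for all but $O(A^{N-cn^2})$ forms $F\in\fA(A)$. A form which is not absolutely irreducible modulo $p$ is degenerate modulo $p$.
\end{lem}

\begin{proof}
Fix $\xi$, and an index $l$ such that $\xi_l$ is a unit. Choose a prime $\ell$ with $(n-1)/10\leq\ell\leq(n-1)/5$, and identify $5\ell$ of the other indices with $\{0,\dots,4\}\times\F_\ell$. The graphs of affine functions give $\ell^2$ sets of five indices, no two of which share a pair.

For a pair $\{i,j\}$ in one of these sets, the coefficient of $x_ix_jx_l^{d-2}$ changes the $(i,j)$ entry of the Hessian at $\xi$ by a unit multiple. It changes no other entry outside row and column $l$, apart from the symmetric one. So, with all other coefficients fixed, the $\ell^2$ minors are polynomials in disjoint sets of ten variables, and in each of them the product along a $5$-cycle has coefficient $2$. In characteristic zero this gives $\operatorname{codim}\cZ_\Q\geq\ell^2-n$.

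A polynomial of degree $5$ in ten variables with a coefficient equal to $2$ vanishes modulo $p^k$ with probability $O(p^{-c_0k})$, where $c_0>0$ is absolute. Summing over $\xi$, we see that a proportion $O(q^{n-c_0\ell^2+\epsilon})$ of the forms modulo $q$ are degenerate. Every integer exceeding $A^{1/2}$ has a divisor in $(A^{1/2},A]$ or a prime factor exceeding $A$. We sum over $q\in(A^{1/2},A]$ in the first case, and apply \eqref{sieve} in the second.

Finally, let $F\bmod p$ be non-zero and reducible over $\overline\F_p$. The common zero locus of its absolutely irreducible factors is defined by forms over $\F_p$ whose degrees sum to at most $d<n$. By Chevalley's theorem it has an $\F_p$-point, and there the Hessian has rank at most $2$.
\end{proof}

\begin{lem}\label{padic}
Suppose that $F$ has a nontrivial $p$-adic zero and is not degenerate modulo $p^k$. Then $\sigma_F(p^l)\geq p^{-12kn}$ for all $l\geq1$.
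\end{lem}

\begin{proof}
We first find a primitive $\x\in\Z_p^n$ with $\nu:=v_p(\nabla F(\x))<6k$ and $v_p(F(\x))>2\nu$. Let $\xi$ be a primitive zero. If $v_p(\nabla F(\xi))<6k$, take $\x=\xi$. Otherwise, some principal $5\times5$ minor of the Hessian $M$ at $\xi$ has valuation less than $k$. Quadratic forms in five variables over $\Q_p$ are isotropic, so there is a primitive $\y$, supported on the corresponding coordinates, with $\y^TM\y=0$. Also $v_p(M\y)<k$. For $\x=\xi+p^{3k}\y$, Taylor's formula gives $v_p(F(\x))\geq9k$ and $\nu<4k$.

By Hensel's lemma, $n-1$ of the coordinates of $\x$ may be varied freely in their classes modulo $p^{2\nu+1}$, and the remaining one adjusted to give a primitive zero. Hence $\sigma_F(p^l)\geq p^{-(2\nu+1)(n-1)}$.
\end{proof}

\subsection{Forms which change sign}
Put $B=A^{n^4}$ and $R=B^{1/1000}$. Let $\fM$ be the set of real numbers within $RB^{-6}$ of a fraction with denominator at most $R$. A pair $\x,\y\in\Z^n\cap[-B,B]^n$ is called \emph{regular} if, for all real $\alpha$ and $\beta$,
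\[
\|\alpha\x^I-\beta\y^I\|\leq A^{-1/10}\ \text{ for all }|I|=6\quad\Longrightarrow\quad\alpha\in\fM.
\]

\begin{lem}\label{regular}
All but $O(B^{2n-10})$ pairs are regular.
\end{lem}

\begin{proof}
Choose $u=10^7$ disjoint blocks of $m=\lfloor n/u\rfloor$ variables. Let $\cG$ be the set of combinations of squarefree sextic monomials in $m$ variables with integer coefficients in $[0,A^{1/20}]$. Then $\#\cG\geq B^{100}$. For $g\in\cG$, let $\tilde g(\x)$ be the sum of the values of $g$ on the $u$ blocks.

Suppose that $(\x,\y)$ is not regular, and round the offending $\alpha,\beta$ to multiples of $B^{-7}$. Then $\alpha$ is at distance at least $\frac12RB^{-6}$ from all fractions with denominator at most $R$, and
\begin{equation}\label{half}
\Bigl|\frac1{\#\cG}\sum_{g\in\cG}e\bigl(\alpha\tilde g(\x)-\beta\tilde g(\y)\bigr)\Bigr|\geq\frac12.
\end{equation}
Fix such $\alpha$ and $\beta$. The mean square of the left side over all pairs is at most $B^{-100}+\max_{g\neq g'}|S(g-g')|^u$, where $S(g)$ is the average of $e(\alpha g)$ over $\Z^m\cap[-B,B]^m$.

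Let $t$ be a non-zero coefficient of $g-g'$, so that $|t|\leq A$. By Dirichlet's theorem there is a reduced fraction $a/q$ with $q\leq B^6R^{-1/2}$ and $|t\alpha-a/q|\leq R^{1/2}/(qB^6)$. The condition on $\alpha$ forces $q>R^{1/2}$. Fix the variables outside the monomial belonging to $t$, and difference once in five of the other six. The proof of Weyl's inequality \cite[Lemma 2.4]{Va} gives
\[
|S(g-g')|^{32}\ll B^\epsilon(q^{-1}+B^{-1}+qB^{-6})\ll B^\epsilon R^{-1/2}.
\]
Thus $|S(g-g')|^u\ll B^{-100}$, and \eqref{half} holds for $O(B^{2n-100})$ pairs. There are $O(B^{14})$ choices for $\alpha$ and $\beta$ modulo $1$.
\end{proof}

Fix a set $\mathcal H$ of $\lceil R^5\rceil$ quintic forms with integer coefficients in $[0,A^{1/4}]$. We call a primitive $\x\in\Z^n$ with $B/2<|\x|\leq B$ \emph{good} if $(\x,\boldsymbol0)$ is regular and the forms in $\mathcal H$ take distinct values at $\x$. If $(\x,\boldsymbol0)$ is not regular, then no pair $(\x,\y)$ is. Hence only $O(R^{10}B^{n-1})$ primitive vectors in this range fail to be good.

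\begin{lem}\label{lift}
Let $\x$ be good and $0\leq l\leq d$. Suppose that $\alpha G(\x)\in\fM$ for every product $G$ of $l$ linear forms with coefficients in $\{0,1\}$. Then $\alpha$ lies within $O(RB^{-6-l})$ of a fraction with denominator at most $R^2$.
\end{lem}

\begin{proof}
We may assume that $l\geq1$. Let $z_1,\dots,z_{2^n}$ be the subset sums of the coordinates of $\x$, with $|z_1|=|\x|$. For $|J|=l$ write $\alpha z^J=\phi_J+O(RB^{-6})$, where $\phi_J$ has denominator at most $R$. For $|J|=l-1$, the number $z_1\phi_{J+e_i}-z_i\phi_{J+e_1}$ is $O(RB^{-5})$ and has denominator at most $R^2$, so it vanishes. Hence $\phi_J=\rho z^J$ for a single rational number $\rho$, and $\alpha=\rho+O(RB^{-6-l})$.

Let $q$ be the denominator of $\rho$. The part of $q$ coprime to $z_i$ divides the denominator of $\rho z_i^l$, so it is at most $R$. Since $\x$ is primitive, each prime divides at most half of the $z_i$. Taking the geometric mean over $i$ gives $q^{1/2}\leq R$.
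\end{proof}

The next lemma shows that good points are separated by small sextic forms.

\begin{lem}\label{separate}
Let $\x$ and $\y$ be good, with $\x\neq\pm\y$. Then there is an integer sextic form $G$ of height at most $A^{1/2}$ with $G(\y)=0$ and $G(\x)\neq0$.
\end{lem}

\begin{proof}
Let $\cD$ be the set of real $\gamma$ with $\|\gamma\y^I\|\leq A^{-1/8}$ for all $|I|=6$. Then $\cD\subseteq\fM$, so each $\gamma\in\cD$ has an associated fraction. We claim that these fractions have a common denominator $q\leq R^2$.

If not, some $O(\log B)$ of them have least common denominator $q'\in(R^2,R^3]$. Each prime power dividing $q'$ divides the denominator of at least half of their subset sums. So some subset sum $\rho$ has denominator in $(R,R^3]$. The corresponding sum $\gamma$ satisfies $\|\gamma\y^I\|\leq A^{-1/10}$ for all $|I|=6$, whence $\gamma\in\fM$. This is impossible, since $\gamma=\rho+O(RB^{-6}\log B)$.

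Put $Y=A^{1/4}$. Sum over integer sextic forms $G$, with $|G|_2$ denoting the Euclidean norm of the coefficients. For $v\in\Z$, Poisson summation gives
\[
\sum_{G(\y)=v}e^{-\pi|G|_2^2/Y^2}=\int_0^1\Theta(\gamma)e(-\gamma v)\,d\gamma,\qquad
\Theta(\gamma)=\prod_{|I|=6}Y\sum_{m\in\Z}e^{-\pi Y^2(\gamma\y^I-m)^2}.
\]
The function $\Theta$ is positive, is $\gg1$ for $|\gamma|\leq B^{-7}$, and is $O(\exp(-A^{1/5}))$ outside $\cD$. Suppose that $q\mid v$ and $|v|\leq B^6/R^2$. Then $\Re e(-\gamma v)\geq1/2$ on $\cD$, so the sum is $\gg B^{-7}$. Forms of height exceeding $A^{1/3}$ contribute $O(\exp(-A^{1/7}))$. Hence there is a sextic form $G_v$ of height at most $A^{1/3}$ with $G_v(\y)=v$.

Suppose now that the lemma fails. Then $G_{v+q}-G_v-G_q$ vanishes at $\x$, so $G_v(\x)=\lambda v$ for a constant $\lambda$. By the box principle, some difference $\Phi$ of two distinct members of $\mathcal H$ satisfies $q\mid\Phi(\y)$ and $|\Phi(\y)|\leq B^5/R^2$. With $v=\Phi(\y)y_i$, the form $\Phi X_i-G_v$ vanishes at $\y$, and so at $\x$. Thus $\Phi(\x)\x=\lambda\Phi(\y)\y$. Since $\Phi(\x)\neq0$, we get $\x=\pm\y$, a contradiction.
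\end{proof}

Put $Q=R^2$, and let $\fN\subset\R/\Z$ be the set of points within $QB^{-d}$ of a fraction with denominator at most $Q$. Define
\[
S_F(\alpha)=\sum_{\x\text{ good}}e(\alpha F(\x)).
\]

\begin{lem}\label{variance}
Let $\psi:\R/\Z\to[0,1]$ be measurable and vanish on $\fN$. Then
\[
\sum_{F\in\fA(A)}\Bigl|\int_0^1\psi(\alpha)S_F(\alpha)\,d\alpha\Bigr|^2\ll A^NB^{2n-2d-1/2}.
\]
\end{lem}

\begin{proof}
Insert the weight $\prod_i\bigl(\sin(\pi a_i/2A)/(\pi a_i/2A)\bigr)^2$, extend the sum to all $\a\in\Z^N$, and apply Poisson summation. The left side is then $\ll A^N\sum_{\x,\y}\operatorname{mes}\mathcal U(\x,\y)$, where the sum is over good $\x,\y$, and
\[
\mathcal U(\x,\y)=\{(\alpha,\beta)\in(\R/\Z)^2:\ \alpha\notin\fN,\ \|\alpha\x^I-\beta\y^I\|\leq A^{-1}\text{ for all }|I|=d\}.
\]
Let $(\alpha,\beta)\in\mathcal U(\x,\y)$. If $(\x,\y)$ is regular, then $\alpha G(\x)\in\fM$ for every product $G$ of $d-6$ linear forms with coefficients in $\{0,1\}$. Lemma \ref{lift} then gives $\alpha\in\fN$. So regular pairs contribute nothing.

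For $6\leq l\leq d$, let $\cD_l(\x)$ be the set of $\gamma\in\R/\Z$ with $\|\gamma\x^I\|\leq A^{-1/3}$ for all $|I|=l$. Since $(\x,\boldsymbol0)$ is regular, Lemma \ref{lift} shows that $\operatorname{mes}\cD_l(\x)\ll R^5B^{-l}$. For fixed $\alpha$, the admissible $\beta$ lie in a translate of $\cD_d(\y)$. Thus the pairs with $\x=\pm\y$ contribute $O(R^5B^{n-d})$, which is acceptable because $n>d$.

For the other pairs, take $G$ from Lemma \ref{separate}. Then $\alpha G(\x)\in\cD_{d-6}(\x)$, and $G(\x)$ is a non-zero integer. Hence $\operatorname{mes}\mathcal U(\x,\y)\ll R^{10}B^{6-2d}$. By Lemma \ref{regular}, these pairs contribute $O(R^{10}B^{2n-2d-4})$.
\end{proof}

We call $F$ \emph{nearly semidefinite} if $F$ or $-F$ is at least $-A^{-n^2}$ throughout the set $\{\x\in\R^n:|\x|=1\}$.

\begin{prop}\label{global}
There is an absolute constant $c>0$ such that all but $O(A^{N-cn^2})$ forms in $\fE(A)$ are nearly semidefinite.
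\end{prop}

\begin{proof}
Let $F\in\fA(A)$ be everywhere locally soluble and not nearly semidefinite. By Lemma \ref{degen} we may assume that $q_F\leq A^{1/2}$. We show that, apart from few exceptions, $F$ has a good zero.

Put $U=R^{10}$ and $\mathfrak B=\{\u\in\R^n:1/2<|\u|\leq1\}$. Let $s(a,q)$ be the average of $e(aF(\x)/q)$ over $\x\bmod q$ with $(\x,q)=1$. Put $\fs(q)=\sum_{a\bmod q,\,(a,q)=1}s(a,q)$. Then $\fs$ is multiplicative, and $\sigma_F(q)=\sum_{t\mid q}\fs(t)$. For $q\leq Q^3$ and $|t|\leq U$, we restore the primitive vectors which are not good, apply M\"obius inversion, and compare the sum over each residue class with an integral. This gives
\[
S_F(a/q+tB^{-d})=\frac{B^n}{\zeta(n)}s(a,q)\int_{\mathfrak B}e(tF(\u))\,d\u+O(B^{n-1/2}).
\]
For $q\leq Q^3$, the functions $\psi_q(\alpha)=\sum_{(a,q)=1}\max\{0,1-B^d\|\alpha-a/q\|/U\}$ have disjoint supports, and
\begin{equation}\label{arc}
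\int_0^1\psi_qS_F=B^{n-d}\Bigl(\frac{\fs(q)\fJ}{\zeta(n)}+O(B^{-1/3})\Bigr),\qquad
\fJ=U\int_{\mathfrak B}\Bigl(\frac{\sin\pi UF(\u)}{\pi UF(\u)}\Bigr)^2d\u.
\end{equation}

To bound $\fJ$ from below, choose $\u_\pm$ with $|\u_\pm|=3/4$ and $\pm F(\u_\pm)\gg A^{-n^2}$. Join them by a polygonal path of bounded length on $|\u|=3/4$. The form $F$ changes sign on every translate of this path by a vector of norm at most a small multiple of $A^{-n^2-1}$. So each translate meets $\{|F|\leq1/(2U)\}$ in a set of length $\gg1/(UA)$. Averaging over the translates gives
\[
\fJ\gg A^{-n^3-n-1}\geq R^{-1/4}.
\]

Let $\psi_0=1-\sum_{q\leq Q}\psi_q$. On $\fN$ we have $\psi_0\leq R^{-8}$, and $\operatorname{mes}\fN\ll R^6B^{-d}$. Apply Lemma \ref{variance} to the restriction of $\psi_0$ to the complement of $\fN$, and to each $\psi_q$ with $Q<q\leq Q^3$. After discarding $O(A^NQ^3B^{-1/4})=O(A^{N-n^2})$ forms, all of these integrals are at most $B^{n-d-1/8}$ in absolute value. By \eqref{arc}, the number of good zeros of $F$ is then
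\begin{equation}\label{count}
B^{n-d}\Bigl(\frac{\fJ}{\zeta(n)}\sum_{q\leq Q}\fs(q)+O(R^{-2})\Bigr).
\end{equation}
Moreover, $|\fs(q)|\leq q^{-3}$ for $Q<q\leq Q^3$.

Let $W=\operatorname{lcm}(1,\dots,\lfloor Q\rfloor)$. Every divisor $q>Q$ of $W$ is a product of coprime integers in $(Q,Q^3]$, so it also satisfies $|\fs(q)|\leq q^{-3}$. Therefore
\[
\sum_{q\leq Q}\fs(q)=\prod_{p^l\|W}\sigma_F(p^l)+O(Q^{-2}).
\]
Let $p_0$ be large in terms of $n$. By Lemma \ref{padic}, the primes with $p\leq p_0$ or $p\mid q_F$ contribute $\gg q_F^{-24n}\geq A^{-12n}$ to the product.

For any other prime, $F$ is absolutely irreducible modulo $p$, and so has $O(p^{n-2})$ singular zeros in $\F_p^n$. Hensel's lemma gives $\sigma_F(p^l)\geq\sigma_F(p)-O(1/p)$. This is at least $1/2$ by the Lang--Weil estimate \cite{LW}, and it is at least $1-O(1/p)$ when $|\fs(p)|\leq p^{-3}$. The primes $p\leq Q$ with $|\fs(p)|>p^{-3}$ have product at most $Q$, since that product divides $W$. Thus the whole product is $\gg A^{-12n}Q^{-\epsilon}\geq R^{-1/4}$, and \eqref{count} is positive.
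\end{proof}

\subsection{Nearly singular polynomials}
We now work in $r=n-1$ affine variables. Let $\cP(k,Y)$ be the set of integer polynomials of degree at most $k$ and height at most $Y$, so that $\fA(A)$ is identified with $\cP(d,A)$. We call $F$ \emph{nearly singular} at $\xi\in[-1,1]^r$ if $|F(\xi)|+|\nabla F(\xi)|\leq A^{-n^2/3}$.

We use the following facts about heights, for $\deg\eta\leq d$ (see \cite[Chapter 1]{BG}).
\begin{itemize}
\item A root of a non-zero polynomial in $\cP(d,Y)$ of one variable has Weil height $O(Y)$.
\item (Liouville's inequality.) If $G\in\cP(k,Y)$ with $k\leq d$, and $G(\eta)\neq0$, then $|G(\eta)|\gg(YH(\eta)^k)^{-\deg\eta}$.
\item Some integer linear form $z$ of height $O(1)$ has $\Q(z(\eta))=\Q(\eta)$. Any form of height $O(1)$ has $H(z(\eta))\ll H(\eta)$.
\end{itemize}
We also need a linear form $z$ with coefficients in $\{0,1\}$ such that
\begin{equation}\label{zeroone}
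H(z(\eta))\gg H(\eta)^{1/2}.
\end{equation}
At each place $v$, at least half of these forms satisfy $|z(\eta)|_v\geq\max_i|\eta_i|_v$, up to a factor $2$ if $v$ is archimedean. Averaging $\log H(z(\eta))$ over $z$ gives \eqref{zeroone}.

Put $h=A^{1/20}$. For $\xi\in[-1,1]^r$, define the set of occupied scales
\[
\Sigma(k,Y)=\{j\in\Z_{\geq0}:\ h^{-j-1}<|G(\xi)|\leq h^{-j}\text{ for some }G\in\cP(k,Y)\}.
\]
An integer polynomial $E$ with $\frac12h^{-j}<|E(\xi)|\leq h^{-j}$ is called a \emph{rung of order $j$}. We record three observations.
\begin{itemize}
\item[(S1)] If $\Sigma(k,2Y)$ has $t$ elements in $[0,s)$, then the values of $\cP(k,Y)$ at $\xi$ are covered by $O(Yh^t)$ intervals of length $h^{-s}$. Indeed, a set of values of diameter at most $h^{-j}$ has diameter at most $h^{-j-1}$ unless $j\in\Sigma(k,2Y)$.
\item[(S2)] If $h^{-j-i}<|G(\xi)|\leq h^{-j}$, then $tG$ is a rung of order $j$ for some integer $1\leq t\leq h^i$.
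\item[(S3)] Given rungs $E_j$ of distinct orders $j\leq s$, the sums $\sum c_jE_j$ with integers $0\leq c_j\leq h/8$ take values at $\xi$ which are at least $h^{-s}/4$ apart.
\end{itemize}
Here and below $s=O(1)$. We fix the parameters
\begin{gather*}
K=\lceil d^{1/20}\rceil,\quad\kappa=50K,\quad D=\kappa+6,\quad b=K^5,\\
s_0=K^7,\quad w=K^8,\quad s_1=K^9,\quad s_2=K^8n,
\end{gather*}
and write
\[
\Sigma_1=\Sigma(1,2h),\quad\Sigma_2=\Sigma(2,h),\quad\Sigma_3=\Sigma(d-2,2h^5),\quad\Sigma_4=\Sigma(d-1,h^{10}).
\]
Each of these sets contains $0$. By (S2), we have $\Sigma_1+\Sigma_3\subseteq\Sigma_4$, and $j-1\in\Sigma_4$ whenever $1\leq j\in\Sigma_1$. A \emph{$\delta$-cell} is a cube of side $\delta$ with vertices in $(\delta\Z)^r$.

\begin{lem}\label{perturb}
Let $\xi\in[-1,1]^r$ and $A^{-n^2/3}\leq\delta\leq1$. Suppose that $G_1,\dots,G_m\in\cP(k,O(h^8))$ satisfy $G_i(\xi)\ll\delta$, and that the matrix of their gradients at $\xi$ has an $m\times m$ minor of absolute value at least $\Delta>0$. Let $\cG\subseteq\cP(d-k,O(h^{12}))$ be a set whose values at $\xi$ are $\gg\delta$ apart. Then the number of $F\in\cP(d,A)$ which are nearly singular at some point within $\delta$ of $\xi$ is
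\[
\ll A^N\Delta^{-1}(A/\#\cG)^{m+1}.
\]
\end{lem}

\begin{proof}
Such an $F$ has $F(\xi),\nabla F(\xi)\ll A\delta$. For $g_0,\dots,g_m\in\cG$, put
\[
F'=F+g_0+g_1G_1+\dots+g_mG_m\in\cP(d,O(A)).
\]
Given $F'$, we have $g_0(\xi)=F'(\xi)+O(A\delta)$, which leaves $O(A)$ choices for $g_0$. Next,
\[
\sum_{i=1}^mg_i(\xi)\nabla G_i(\xi)=\nabla(F'-g_0)(\xi)+O(A\delta).
\]
Comparing volumes in the $m$ coordinates of the minor leaves $O(A^m/\Delta)$ choices for $g_1,\dots,g_m$. Hence the map $(F,g_0,\dots,g_m)\mapsto F'$ has fibres of size $O(A^{m+1}/\Delta)$.
\end{proof}

We first treat the points at which few scales are occupied.

\begin{lem}\label{algebraic}
Suppose that $\#(\Sigma_3\cap[0,b))\leq\kappa$, and that $F\in\cP(d,A)$ is nearly singular at $\xi$. Then $F$ and $\nabla F$ vanish at an algebraic point $\eta$ with $\deg\eta\leq D$ and $H(\eta)\leq h^{10D/d}$.
\end{lem}

\begin{proof}
By (S1), among any $h^D$ polynomials in $\cP(d-2,h^5)$, two have values at $\xi$ within $h^{-b}$ of each other. Apply this to the polynomials in $x_i$ of degree less than $D$ with coefficients in $[0,h]$. We obtain algebraic numbers $\eta_i$ with $\deg\eta_i<D$, $H(\eta_i)\ll h$ and $|\xi_i-\eta_i|\leq h^{-b/D}$.

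Suppose that $\eta=(\eta_1,\dots,\eta_r)$ violates one of the two stated bounds, and let $\eta'$ be its shortest initial segment which does so. Then $\deg\eta'\leq D^2$ and $H(\eta')\leq h^2$. We choose a linear form $z$ and parameters $k,Y$ as follows.
\begin{itemize}
\item If $\deg\eta'>D$, let $z(\eta')$ generate $\Q(\eta')$, and put $k=D$ and $Y=h$.
\item Otherwise $H(\eta')=h^\theta$ with $10D/d<\theta\leq2$. Take $z$ from \eqref{zeroone}, applied to $\eta'$, and put $k=\lceil3D/\theta\rceil$ and $Y=h^{\theta/3}$.
\end{itemize}
Write $\zeta=z(\eta')$. In both cases $k\leq d-2$, $Y\leq h$, $Y^k\geq h^D$ and $H(\zeta)^k\ll h^{3D+2}$. Moreover, no non-zero integer polynomial $g$ of degree less than $k$ and height at most $Y$ vanishes at $\zeta$.

Liouville's inequality gives $|g(\zeta)|\gg h^{-4D^3}$ for such $g$, while $g(z(\xi))-g(\zeta)\ll h^{1-b/D}$. Since $b/D>4D^3+2$, it follows that $|g(z(\xi))|>h^{-b}$. So the polynomials $g(z(\x))$, where $g$ has coefficients in $[0,Y]$, contradict the first sentence of the proof. Thus $\eta$ satisfies both bounds.

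Now let $G$ be $F$ or one of its first partial derivatives. Then $G(\eta)\ll h^{20-b/D}$. If $G(\eta)\neq0$, Liouville's inequality would give $|G(\eta)|\gg h^{-20D-10D^2}$. Hence $G(\eta)=0$.
\end{proof}

The next lemma shows that we may assume linear polynomials to occupy almost every scale that polynomials of high degree do.

\begin{lem}\label{stable}
Only $O(A^{N-Kn})$ polynomials $F\in\cP(d,A)$ are nearly singular at a point $\xi$ for which $\#((\Sigma_4\setminus\Sigma_1)\cap[0,s_1))\geq\kappa$.
\end{lem}

\begin{proof}
Fix $t=\#(\Sigma_1\cap[0,s_1))$, and put $\delta=h^{-s_1}$, $M=t+2$ and $m=r-M$. By (S1) and the box principle, any $M$ variables support a non-zero integer linear form $L$ of height at most $h$ with $|L(\xi)|\leq\delta$. Remove the variable with the largest coefficient in $L$, and repeat. We obtain forms $L_1,\dots,L_m$ whose minor on the removed variables is triangular and non-zero.

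There are $O(h^{Mm})$ possible systems $L_1,\dots,L_m$. By back-substitution, each confines $\xi$ to $O(\delta^{-M})$ of the $\delta$-cells. In each cell that occurs, choose one such $\xi$. By (S2) and (S3), Lemma \ref{perturb} applies with $k=1$, $\Delta=1$ and $\#\cG\gg h^{t+\kappa}$. The number of $F$ is therefore
\[
\ll A^Nh^{Mm}\delta^{-M}h^{(20-t-\kappa)m}=A^Nh^{s_1M+(22-\kappa)m}.
\]
This suffices, since $s_1M\leq n$ and $m\geq n/2$.
\end{proof}

An unbroken sequence of rungs controls the gradient as well as the value.

\begin{lem}\label{jets}
Let $s_0<s\leq s_2+3$ and $\delta=h^{-s}$. Suppose that there are rungs $E_j\in\cP(4,O(h^6))$ at $\xi$ of every order $j\in[s_0,s]$. Then the number of $F\in\cP(d,A)$ which are nearly singular at some point within $\delta$ of $\xi$ is $O(A^N\delta^nh^{3s_0n})$.
\end{lem}

\begin{proof}
Call $G\in\cP(5,O(h^7))$ \emph{null} if $G(\xi)\ll\delta$. Greedy division shows that each $E_j$ is a null polynomial plus $\sum_{l>j}c_lE_l$, with integers $c_l\ll h$. Likewise $x_iE_{s_0}$ is a null polynomial plus $\sum_{l\geq s_0}c_lE_l$.

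Let $T=\sum_{l\geq j}t_lE_l$ have real coefficients $t_l\ll h$, and suppose that $T(\xi)\ll\delta$. We claim that $T$ is a combination of $O(1)$ null polynomials with real coefficients $O(1)$. The condition on $T(\xi)$ forces $t_j\ll1$. Substituting the above expression for $E_j$ thus reduces the claim for $j$ to the claim for $j+1$, and the claim follows by induction.

In particular, $(x_i-\xi_i)E_{s_0}$ is such a combination. Its gradient at $\xi$ is $E_{s_0}(\xi)$ times the $i$th unit vector. By multilinearity, the gradients of some $r$ null polynomials have determinant $\gg h^{-s_0r}$ in absolute value. Now apply Lemma \ref{perturb} with $m=r$ and $k=5$. By (S3) we may take $\#\cG\gg\delta^{-1}h^{-s_0}$.
\end{proof}

Our last auxiliary lemma shows that long gaps in $\Sigma_2$ are very rare.

\begin{lem}\label{gap}
Let $w\leq s\leq s_2$ and $\delta=h^{-s-3}$. The points $\xi$ with $\Sigma_2\cap(s-w,s]=\emptyset$ lie in $O(\delta^{-r}h^{-wr/5})$ of the $\delta$-cells.
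\end{lem}

\begin{proof}
Put $M=s-w+3$. For each set $S$ of $\lceil r/2\rceil$ indices, fix $M$ monomials $x_ix_j$ with distinct $i,j\in S$. This is possible because $M\leq n^2/10$. Let $\mathcal Q_S$ be the set of their non-zero integer combinations of height at most $h$.

By the box principle, some $G\in\mathcal Q_S$ has $G(\xi)\ll h^{1-M}$. The gap in $\Sigma_2$ then forces $|G(\xi)|\leq h^{-s-1}=h^2\delta$. Let $\mathcal X$ be the set of lower vertices of the cells in question. For every $\x\in\mathcal X$ and every $S$, some $G\in\mathcal Q_S$ thus has $G(\x)\ll h^2\delta$.

Write $\#\mathcal X=(\delta X)^{-r}$, so that $X\gg1$, and give $\mathcal X$ the uniform probability measure. Let $p_i(\x)$ be the conditional probability of the coordinate $x_i$, given $x_1,\dots,x_{i-1}$. Then $\prod_ip_i(\x)=(\delta X)^r$. With probability at least $1/2$, we have $p_i(\x)\gg\delta$ for all $i$. In that case there is a set $S$ as above with
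\begin{equation}\label{spread}
p_i(\x)\ll X^2\delta\qquad(i\in S).
\end{equation}

Fix $S$ and $G\in\mathcal Q_S$. Let $x_k$ be the last variable occurring in $G$, and write $G=x_kL+G_0$. Here $L\neq0$ is linear, and $L$ and $G_0$ involve only earlier variables from $S$. Let $\delta\leq t\ll h$. Conditioning on the coordinates before the last variable of $L$ shows that \eqref{spread} and $|L(\x)|\leq t$ hold together with probability $O(X^2t)$. Given $x_1,\dots,x_{k-1}$ with $|L(\x)|\asymp t$, the conditions $p_k(\x)\ll X^2\delta$ and $G(\x)\ll h^2\delta$ hold together with probability $O(X^2h^2\delta/t)$.

Summing dyadically over $t$, we find that \eqref{spread} and $G(\x)\ll h^2\delta$ hold with probability $O(X^4h^2\delta\log A)$. Summing over $S$ and $G$ gives
\[
1\ll h^MX^4h^2\delta\log A=X^4h^{2-w}\log A.
\]
Hence $X\gg h^{w/5}$.
\end{proof}

\begin{prop}\label{real}
All but $O(A^{N-Kn})$ polynomials $F\in\cP(d,A)$ have the following property. If $F$ is nearly singular at some point of $[-1,1]^r$, then $F$ and $\nabla F$ vanish at an algebraic point $\eta$ with $\deg\eta\leq D$ and $H(\eta)\leq A^{D/d}$.
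\end{prop}

\begin{proof}
By Lemmas \ref{algebraic} and \ref{stable}, it suffices to count the $F$ which are nearly singular at a point $\xi$ with
\[
\#(\Sigma_3\cap[1,b))\geq\kappa\quad\text{and}\quad\#((\Sigma_4\setminus\Sigma_1)\cap[0,s_1))<\kappa.
\]
Let $j\in\Sigma_1$ with $j\leq s_1-b$. Since $j+\Sigma_3\subseteq\Sigma_4$, the interval $(j,j+b)$ contains at least $\kappa$ elements of $\Sigma_4$, and hence an element of $\Sigma_1$. So the gaps of $\Sigma_1$ in this range are shorter than $b$. The last integer of each gap lies in $\Sigma_4\setminus\Sigma_1$, so there are fewer than $\kappa$ gaps. Thus $\Sigma_1$ omits at most $\kappa b$ integers from $[0,s_1-b]$. As $s_0\geq2\kappa b$, every integer in $[s_0,s_0+w]$ lies in $\Sigma_1+\Sigma_1$.

Let $s$ be the least integer in $[w,s_2)$ with $\Sigma_2\cap(s-w,s]=\emptyset$, and put $s=s_2$ if there is none. Given $j\in[s_0,s+3]$, let $j'$ be the largest element of $\Sigma_2$ not exceeding $\min(j-s_0,s-1)$. The minimality of $s$ shows that $s_0\leq j-j'\leq s_0+w$. Hence $j\in\Sigma_2+\Sigma_1+\Sigma_1$, and (S2) provides a rung of order $j$ in $\cP(4,O(h^6))$.

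Fix $s$ and put $\delta=h^{-s-3}$. By Lemma \ref{jets}, each $\delta$-cell containing such a point $\xi$ accounts for $O(A^N\delta^nh^{3s_0n})$ polynomials $F$. If $s=s_2$, there are $O(\delta^{1-n})$ cells, and the total is $O(A^Nh^{3s_0n-s_2})$. If $s<s_2$, Lemma \ref{gap} shows that the total is $O(A^Nh^{3s_0n-wr/5})$. Both bounds are $O(A^{N-Kn})$.
\end{proof}

Finally, we count the polynomials which are singular at a given algebraic point.

\begin{lem}\label{exact}
Let $\deg\eta\leq d$ and $X\geq1$, and put $T=\max\{X^{\deg\eta},\min(X,H(\eta)^{1/2})^d\}$. Then $O(X^NT^{2-n})$ polynomials $F\in\cP(d,X)$ satisfy $\nabla F(\eta)=0$.
\end{lem}

\begin{proof}
Choose a non-zero integer linear form $z$ of height $O(1)$, either with $\Q(z(\eta))=\Q(\eta)$ or satisfying \eqref{zeroone}. For one of these choices, there is a set $\cG$ of $\gg T$ polynomials in one variable, of degree less than $d$ and height at most $X$, with distinct values at $z(\eta)$. We may assume that $z$ involves $x_1$.

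For $g_2,\dots,g_r\in\cG$, put $F'=F+\sum_{i=2}^rx_ig_i(z)\in\cP(d,O(X))$. The vector $\nabla F'(\eta)$ equals $(0,g_2(z(\eta)),\dots,g_r(z(\eta)))$ plus a multiple of $\nabla z$. So $F'$ determines the $g_i$, and then $F$.
\end{proof}

\section{Proof of Theorem 1.1 and Theorem 1.2}

We begin with a reduction common to both theorems. Suppose that $F\in\fE(A)$ is nearly semidefinite. After permuting the variables, $F$ has a real zero $(\xi,1)$ with $\xi\in[-1,1]^r$. For a suitable choice of sign, $f=\pm F(x_1,\dots,x_r,1)$ is at least $-2^dA^{-n^2}$ on $[-2,2]^r$. Moving a distance $t=A^{-(n^2+1)/2}$ from $\xi$ in the direction of $-\nabla f(\xi)$ gives
\[
t|\nabla f(\xi)|\ll A^{-n^2}+At^2.
\]
Hence $f$ is nearly singular at $\xi$. Propositions \ref{global} and \ref{real} now give the following statement.

\begin{itemize}
\item[$(*)$] All but $O(A^{N-Kn})$ forms in $\fE(A)$ are nearly semidefinite and singular at a point $\eta\in\P^{n-1}(\overline\Q)$ with $2\leq\deg\eta\leq D$ and $H(\eta)\leq A^{D/d}$.
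\end{itemize}
Degree $1$ is excluded because these forms have no rational zero.

\begin{proof}[Proof of Theorem \ref{thm1}]
By considering the minimal polynomials of the coordinates, we see that there are $O(H^{m(m+1)n})$ points of degree at most $m$ and height at most $H$.

Suppose first that $3\leq\deg\eta\leq D$ in $(*)$. In Lemma \ref{exact}, with $X=A$, we have $T\geq A^{2.7}H(\eta)^{d/20}$. Since $D(D+1)n<d(n-2)/20$, a dyadic summation shows that these points account for $O(A^{N-2.7(n-2)})=O(A^{N-5n/2})$ forms.

Now let $\deg\eta=2$ and $H=H(\eta)$. The ideal $I$ of the pair $\{\eta,\bar\eta\}$ is generated over $\Q$ by integer linear forms $L_1,\dots,L_{n-2}$ and an integer quadratic form $L_0$, all of height $O(H^2)$. For the former we take equations of the line through the pair, formed from its Pl\"ucker coordinates. For the latter we homogenise the minimal polynomial of an irrational ratio of coordinates.

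In suitable complex coordinates $I=(y_1y_2,y_3,\dots,y_n)$. Inspecting monomials shows that $W_\eta$ is the part of degree $d$ of $I^2$, and that it has codimension $2n$. Thus $\Lambda_\eta$ has successive minima $O(H^4)$. For a large constant $C$, it follows that
\begin{equation}\label{lattice}
\#(\Lambda_\eta\cap[-X,X]^N)\asymp X^{N-2n}/\det\Lambda_\eta\qquad(X\geq CH^4).
\end{equation}
Comparing this with Lemma \ref{exact} at $X=CH^4$ gives
\[
(\det\Lambda_\eta)^{-1}\ll H^{8n-d(n-2)/2}\leq H^{-7n}.
\]
Hence $\sum_\eta(\det\Lambda_\eta)^{-1}$ converges.

Let $E_\eta(A)$ be the number of nearly semidefinite forms in $\fE(A)\cap\Lambda_\eta$. So far we have shown that
\begin{equation}\label{upper}
\#\fE(A)\leq\sum_{\substack{\{\eta,\bar\eta\}\\H(\eta)\leq A^{D/d}}}E_\eta(A)+O(A^{N-5n/2}).
\end{equation}
By \eqref{lattice}, every term of this sum is $O(A^{N-2n}/\det\Lambda_\eta)$, uniformly in $\eta$.

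We next evaluate $E_\eta(A)$ for fixed $\eta$, allowing implicit constants to depend on $\eta$. With $\omega=x_1^2+\dots+x_n^2$, put
\[
F_0=\omega^{d/2-2}\bigl(L_0^2+\omega(L_1^2+\dots+L_{n-2}^2)\bigr)\in\cK_\eta.
\]
Every $F\in W_\eta$ lies in $I^2$, so $|F|\leq C_FF_0$ on $\R^n$ for some constant $C_F$. Therefore $\cK_\eta$ has non-empty interior $\cK_\eta^\circ$ in $W_\eta$. Each $F\in\cK_\eta^\circ$ is at least a positive multiple of $F_0$. So its real projective zeros are exactly $\eta$ and $\bar\eta$ if $\eta$ is real, and it has none otherwise.

If $F\in\Lambda_\eta\cap\fA(A)$ is nearly semidefinite, then by compactness $F/A$ lies within $o(1)$ of $\pm\cK_\eta$. As $\cK_\eta$ is convex, all but $o(A^{N-2n})$ such forms lie in $\pm\cK_\eta^\circ$. In particular, $E_\eta(A)=o(A^{N-2n})$ when $\eta$ is not real.

When $\eta$ is real, a form in $\pm\cK_\eta^\circ\cap\Lambda_\eta$ has a real zero and no rational zero. So it lies in $\fE(A)$ precisely when it has height at most $A$ and is $p$-adically soluble for all $p$. We count these forms by the method of Poonen and Stoll \cite[Lemmas 20 and 21]{PS}.

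The soluble forms in $\Lambda_\eta\otimes\Z_p$ constitute a semialgebraic set \cite{Ma}, whose boundary therefore has measure zero. It contains a neighbourhood of $L_1^{d-1}L_2$, which has a non-singular rational zero, so $\mu_{\eta,p}>0$. For large $p$, an insoluble form reduces into $\cZ$, by the Lang--Weil estimate, Hensel's lemma and Lemma \ref{degen}. That lemma also shows that $\cZ$ meets $W_\eta$ in codimension at least $2$. Hence $\mu_{\eta,p}=1-O(p^{-2})$, and \eqref{sieve} shows that the primes $p>X$ remove $O(A^{N-2n}(X^{-1}+A^{-1}))$ forms.

We treat the primes $p\leq X$ by the Chinese remainder theorem, and let first $A$ and then $X$ tend to infinity. This gives
\begin{equation}\label{limit}
\lim_{A\to\infty}\frac{E_\eta(A)}{A^{N-2n}}=\frac{2\operatorname{vol}(\cK_\eta\cap[-1,1]^N)}{\det\Lambda_\eta}\prod_p\mu_{\eta,p}>0.
\end{equation}
The same limit holds if we count only the forms in $\pm\cK_\eta^\circ$.

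By \eqref{upper}, \eqref{limit} and dominated convergence, $c_{d,n}$ is finite and $\limsup A^{2n-N}\#\fE(A)\leq c_{d,n}$. The sets $\pm\cK_\eta^\circ$ belonging to different real pairs are disjoint, since a form in one of them determines the pair as its real zero locus. Summing \eqref{limit} over finitely many pairs therefore gives $\liminf A^{2n-N}\#\fE(A)\geq c_{d,n}>0$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Every non-singular form in $\fE(A)$ is among the exceptions in $(*)$. Since $K\geq d^{1/20}$, the first assertion follows.

A non-zero integer form of degree $d$ takes a value of modulus $\gg1$ on $\{|\x|=1\}$. If $d$ is odd, it takes such values of both signs, and so is not nearly semidefinite. The second assertion now follows from Proposition \ref{global}.
\end{proof}

\end{document}
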